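# Unique ergodicity of interval exchanges along curves and submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minsky and Weiss proved that almost every interval exchange on a curve is uniquely ergodic, provided that *every* invariant measure pairs positively with the velocity of the curve. We prove that it suffices for *one* invariant measure, for example Lebesgue measure, to pair nontrivially. This solves Mahler's problem for interval exchanges in every genus for all analytic families that are not Legendrian. In genus two we solve it for all families. It also follows that the minimal, non-uniquely ergodic exchanges form a null set in every $C^2$ submanifold of codimension less than the genus, and this bound is sharp.

## 1. Introduction

Fix an irreducible permutation $\sigma$ of $\{1,\dots,d\}$, $d\ge2$. For $\lambda\in\mathbb R^d_+$ put
$$x_i=\sum_{a\le i}\lambda_a,\qquad y_j=\sum_{\sigma(a)\le j}\lambda_a .$$
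The interval exchange $T_\lambda$ translates $I_a=[x_{a-1},x_a)$ onto $[y_{\sigma(a)-1},y_{\sigma(a)})$. The translation is $\tau_a=Q(\lambda,e_a)$. Here $Q$ is the alternating form which, for $a>b$, has $Q(e_a,e_b)=1$ if $\sigma(a)<\sigma(b)$ and $Q(e_a,e_b)=0$ otherwise. Its rank is $2g$, where $g$ is the genus.

Almost every $T_\lambda$ is uniquely ergodic [M, V82]. For $g\ge2$, however, the minimal exceptions have Hausdorff codimension less than one [MS]. *Mahler's problem for interval exchanges* [W, MW] asks whether almost every point is uniquely ergodic on each analytic curve or submanifold that lies in no hyperplane.

Let $\beta:U\to\mathbb R^d_+$ be a $C^1$ map on an open set $U\subset\mathbb R^k$, and write $T_s=T_{\beta(s)}$. For a $T_s$-invariant probability measure $\mu$ put $\hat\mu=(\mu(I_1),\dots,\mu(I_d))$. The **drift** of $\mu$ is the linear form
$$v\longmapsto Q(d\beta_s(v),\hat\mu).$$
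The drift of Lebesgue measure is a nonzero multiple of $Q(\beta,d\beta)$. We call $\beta$ **Legendrian** if $Q(\beta,d\beta)\equiv0$.

### Previous results

Kerckhoff, Masur and Smillie [KMS] treated the lines that come from turning the direction on a fixed translation surface. Veech [V99] treated fractal measures on those lines.

The best general result is due to Minsky and Weiss [MW, Theorem 6.2]. They prove almost sure unique ergodicity on a $C^2$ curve if, at almost every parameter, *all* invariant measures and all connections have positive drift. This hypothesis concerns the very measures that one wants to exclude.

It has been verified for the curve $(s,s^2,\dots,s^d)$, in [MW] for the symmetric permutation and by Rühr [R] for all permutations. Frączek [F] verified it for certain billiards. It also holds locally near a suitable exchange already known to be uniquely ergodic; see [DS]. Certain curves of torus covers were treated by homogeneous dynamics in [FSU].

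Some hypothesis is needed. Hooper and Weiss [HW] found a segment through a uniquely ergodic exchange all of whose other points are periodic.

### New results

Following [KLW], call a locally finite measure $\nu$ on $\mathbb R^k$ **absolutely decaying** if there are $C_0,\alpha_0,r_0>0$ with
$$\nu\big(B(s,r)\cap P^{\varepsilon r}\big)\le C_0\,\varepsilon^{\alpha_0}\,\nu(B(s,r))$$
for all $s\in\operatorname{supp}\nu$, $r\le r_0$, $\varepsilon>0$ and all affine hyperplanes $P$. Here $X^r$ denotes the open $r$-neighbourhood of $X$. Examples are Lebesgue measure and the decaying Federer measures of [MW].

Let $\epsilon_n$ be the length of the shortest interval of the partition $\bigvee_{l<n}T^{-l}\{I_a\}$.

**Theorem A.** *Let $\beta$ be $C^1$ and let $\nu$ be absolutely decaying. For $\nu$-almost every $s\in U$ the following holds. If $T_s$ is minimal and at least one of its invariant measures has nonzero drift, then $T_s$ is uniquely ergodic. Moreover $\limsup n\epsilon_n>0$, and there is $A=A(s)$ such that*
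$$\epsilon_n\ge n^{-1}(\log n)^{-A}\quad\text{for all large }n.\tag{1}$$

Inequality (1) is a strong analogue of "not very well approximable" in Mahler's original conjecture.

**Theorem B.** *Let $U$ be connected and $\beta$ real analytic. Then $T_s$ is uniquely ergodic for Lebesgue-almost every $s$ in each of the following cases.*

*(a) The coordinates of $\beta$ are linearly independent over $\mathbb Q$, and $\beta$ is not Legendrian.*

*(b) The coordinates of $\beta$ are linearly independent over $\mathbb R$, and $g\le2$.*

The only case of Mahler's problem that we do not settle is that of Legendrian families in genus $g\ge3$.

**Corollary C.** *Let $\mathcal N$ be the set of $\lambda$ for which $T_\lambda$ is minimal but not uniquely ergodic.*

1. *$\mathcal N$ is null in every $C^2$ submanifold of $\mathbb R^d_+$ of codimension less than $g$.*
2. *$\mathcal N$ is null in every linear subspace on which $Q$ does not vanish identically, and in every line $a+sb$ with $Q(a,b)\ne0$.*
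3. *For every absolutely decaying measure on $\mathbb R^d$, almost every $\lambda\in\mathbb R^d_+$ is uniquely ergodic.*

Part 1 is sharp. For $d=2g$ and the symmetric permutation there are minimal exchanges with $g$ ergodic measures [Y]. The vectors $\hat\mu$ of such an exchange generate a cone of codimension $g$ contained in $\mathcal N$. Part 2 makes global the local theorem of Weiss in [DS] on exchanges with linear restrictions.

### Method

The proof of Theorem A is combinatorial and does not use moduli space. Near-connections with nonzero drift are rare. We make no attempt to control those with zero drift.

Instead we follow a part of the Rauzy graph that carries a measure with nonzero drift. It is attached to the rest of the graph by narrow edges, and we wait until these edges matter. The waiting time depends only on coarse information about $s$, so with high probability the part is intact at that time. It then absorbs an edge, and its Betti number increases. After at most $d$ steps it is the whole graph.

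The covering argument in Lemma 5 is modelled on [MW02], and Lemma 8 is an idea of Boshernitzan [B]. Induction on topological complexity goes back to [KMS]. The evolution of Rauzy graphs is a standard tool; see [DF].

## 2. Words, events and Rauzy graphs

In this section $T=T_\lambda$, and $\kappa$ is a finite $T$-invariant measure.

For a word $u=u_1\cdots u_n$ in the letters $1,\dots,d$, put $\ell(u)=n$, $\tau_u=\sum_l\tau_{u_l}$, and
$$z_u^-=\max_l\,(x_{u_l-1}-\tau_{u_1\cdots u_{l-1}}),\qquad z_u^+=\min_l\,(x_{u_l}-\tau_{u_1\cdots u_{l-1}}).$$
The points whose itinerary begins with $u$ form the interval $I_u=[z_u^-,z_u^+)$. Its length $|u|=\max(0,z_u^+-z_u^-)$ is the **width** of $u$, and $u$ is **admissible** if $|u|>0$. Put $\kappa(u)=\kappa(I_u)$. Passing to a subword does not decrease $\kappa$.

An **event** is a triple $(j,u,i)$ with $1\le i,j<d$ such that both
$$p=y_j\qquad\text{and}\qquad q=x_i-\tau_u$$
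are interior to $I_u$. Its **length** is $\ell(u)$. The points $p,q$ cut $I_u$ into a **left margin**, a possibly empty **gap**, and a **right margin**. We use the same names for the lengths of these three intervals.

**Lemma 1.** *For each $w\ge0$, fewer than $d^2$ events satisfy $\kappa(\text{gap})\le w<\kappa(\text{left margin})$.*

*Proof.* Let $(j,u,i)$ and $(j,u',i)$ be two such events, with $\ell(u)\le\ell(u')$. Then $u$ is both a prefix and a suffix of $u'$. It suffices to show that $u=u'$. Let $p,q$ be the two points for $u$.

Suppose $q\le p$. The part of $I_{u'}$ to the left of $p$ has measure greater than $w$, so $q$ is interior to $I_{u'}$. Then $x_i$ is interior to $T^{\ell(u)}I_{u'}$. This is impossible if $u'$ is longer than $u$.

Suppose $p\le q$. In the same way, $p+\tau_u$ is interior to $T^{\ell(u')}I_{u'}$. Then $y_j$ is interior to $T^{\ell(u')-\ell(u)}I_{u'}$, which is again impossible if $u'$ is longer. ∎

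**Lemma 2.** *Suppose $T$ has no periodic point. Let $(j,u,i)$ be an event of length $n\ge2d$, with left margin $a$, gap $x$ and right margin $b$. Then some proper subword of $u$, of length at least $n/(2d+2)$, is the word of an event with left margin at least $a$ and gap at most $x+b$.*

*Proof.* Call an index $l$ critical if it attains the minimum defining $z_u^+$. Two critical indices with the same letter would give a subword $v$ with $\tau_v=0$, and hence periodic points. So there are between $1$ and $d$ critical indices.

Delete them, and let $v=u_{l+1}\cdots u_{l'-1}$ be the longest remaining block. Then $\ell(v)\ge(n-d)/(d+1)$. With $t=\tau_{u_1\cdots u_l}$ we have $z_v^-\le z_u^-+t$ and $z_v^+>z_u^++t$.

Put $p'=p$ if $l=0$, and $p'=z_u^++t=y_{\sigma(u_l)}$ otherwise. Put $q'=q+t=x_i-\tau_v$ if $l'=n+1$, and $q'=z_u^++t=x_{u_{l'}}-\tau_v$ otherwise. Both points lie in $[\min(p,q)+t,\ z_u^++t]$, which is interior to $I_v$. They define the required event. ∎

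Both lemmas also hold with left and right interchanged.

The **Rauzy graph** $G_n$ at **level** $n$ has the admissible words of length $n$ as vertices. Its edges are the admissible words of length $n+1$, each directed from its prefix to its suffix. The measure of a vertex equals the total measure of its incoming edges, and also that of its outgoing edges.

The in-degree of $u$ is one plus the number of $y_j$ interior to $I_u$. The out-degree is one plus the number of $x_i$ interior to $T^nI_u$. Hence $G_n$ has at most $d-1$ more edges than vertices, and at most $dn$ vertices. It has at most $d$ components, since the orbit of each $z_u^-$ meets $\{x_0,\dots,x_{d-1}\}$.

It follows that $G_n$ is a union of at most $4d$ **branches**, that is, maximal paths or cycles whose inner vertices have in-degree and out-degree one. Every invariant measure is constant on the edges of a branch.

For the rest of this section assume that $T$ is minimal. Then $G_n$ is connected, its first Betti number $b_1$ is at most $d$, and the widths tend uniformly to zero. We consider only levels so large that all in-degrees and out-degrees are at most two. A vertex $u$ has both degrees equal to two exactly when it is the word of an event. The admissible words $cua$, with $c,a$ letters, then correspond to the two margins and, if it is nonempty, the gap.

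**Lemma 3.** *Let $n\ge m$, and let $H$ be one of two outgoing, or one of two incoming, edges at a vertex $u$ of $G_n$. Then one of the following holds.*

- *$I_H$ is an iterate of $I_{H'}$ for a subword $H'$ of $H$ of length $m+1$.*
- *$I_H$ is an iterate of the gap of an event whose word is a subword of $u$ of length at least $m$.*

*Proof.* Say $H=ua$; the other case is symmetric. Take the shortest suffix of $H$ of length at least $m+1$ that has the same width as $H$. If its length exceeds $m+1$, write it as $cu'a$. By the choice of this suffix, $u'a$ has two left extensions. Also $cu'$ has two right extensions, because it is a suffix of $u$. So $u'$ is the word of an event, and $cu'a$ corresponds to its gap. ∎

Let $C\subset G_m$ be a subgraph, and let $\kappa(C)$ be the total measure of its vertices. An **exit** of $C$ is an edge outside $C$ that starts in $C$, and an **entrance** is one that ends in $C$. Both are called **holes**. The exits and the entrances have the same total measure, which we denote by $F_\kappa(C)$. A union of branches has at most $4d$ exits.

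A **path in $C$** is a vertex of $C$, or a longer admissible word all of whose subwords of length $m+1$ are edges of $C$. Define $C^{(n)}\subset G_n$ as follows.

- For $n\ge m$, its vertices and edges are the paths in $C$ of lengths $n$ and $n+1$.
- For $n<m$, they are the subwords of vertices of $C$ of lengths $n$ and $n+1$. We then call $C^{(n)}$ a **projection** of $C$. It is connected if $C$ is.

For $h\ge0$, an **$h$-component** is a connected component of the graph of vertices and edges of $\kappa$-measure greater than $h$. A vertex is **$h$-regular** if it is not the word of an event with $\kappa(\text{gap})\le h$.

**Lemma 4.** *(i) Let $C\subset G_n$ be an $h$-component with at least one edge, all of whose vertices are $h$-regular. Then $C^{(n+1)}$ is an $h$-component, its projection is $C$, and it has the same Betti number as $C$. Its exits and entrances correspond bijectively to those of $C$, and corresponding intervals are iterates of each other.*

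*(ii) Let $C'\subset G_{n+1}$ be an $h$-component whose projection $C\subset G_n$ has only $h$-regular vertices. Then $C$ is an $h$-component and $C'=C^{(n+1)}$.*

*Proof.* Let $u$ be $h$-regular with $\kappa(u)>h$. Form the bipartite graph $\Gamma_u$ on the incoming edges $cu$ and the outgoing edges $ua$ of measure greater than $h$. Join $cu$ to $ua$ when $cua$ is admissible. We claim two things.

- $\Gamma_u$ is a nonempty tree, and its edges $cua$ have measure greater than $h$.
- An incoming or outgoing edge of measure at most $h$ extends in exactly one way to a word $cua$, and its partner in that word has measure greater than $h$.

If one of the degrees of $u$ is one, then $\Gamma_u$ is a star and both claims are clear. Otherwise the gap joins one incoming and one outgoing edge, and all three have measure greater than $h$. Each of the two remaining edges is a margin and is attached to one of these two. This proves the claims.

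(i) The graph $C^{(n+1)}$ is obtained from the disjoint union of the trees $\Gamma_u$, $u\in C$, by identifying the two copies of each edge of $C$. So it is connected and has the Euler characteristic of $C$. The second claim identifies its holes.

(ii) For $u\in C$ the tree $\Gamma_u$ meets $C'$, and hence lies in $C'$. So every edge at $u$ of measure greater than $h$ belongs to $C$. Now apply (i). ∎

Suppose $C\subset G_m$ and (i) applies at each of the levels $m,\dots,n-1$. Then for *every* invariant measure $\kappa'$,
$$\kappa'(C^{(n)})=\kappa'(C)-(n-m)F_{\kappa'}(C).\tag{2}$$

## 3. Estimates in parameter space

For any triple $e=(j,u,i)$, let $\phi_e(s)$ be the value of $y_j+\tau_u-x_i$ at $\beta(s)$. It is a linear form in $\beta(s)$ with coefficients bounded by $2\ell(u)$. When $e$ is an event, its gap is $|\phi_e|$.

Choose $\varepsilon_0>0$ with $3^kC_0(2\varepsilon_0)^{\alpha_0}\le\frac12$. Fix $\delta>0$ and a ball $B$ of radius $\rho_0\le r_0$ with $\overline{2B}\subset U$, so small that
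$$\|d\phi_e(s)-d\phi_e(s')\|\le\varepsilon_0\,\delta\,\ell(u)\qquad\text{for all }e\text{ and all }s,s'\in2B .$$
Countably many such balls cover $U$. So it suffices to prove Theorem A for those $s\in B$ at which some *ergodic* measure has drift of norm greater than $\delta$.

Call $e$ **drifting** if $\|d\phi_e(s)\|\ge\delta\,\ell(u)$ for some $s\in B$. The formulas of §2 define the width, the gap and the two margins for all $s$, and $e$ is an event exactly when both margins are positive. There is $\Lambda\ge1$ such that these functions are all $\Lambda\ell(u)$-Lipschitz on $2B$. Below, $\nu$ also denotes outer measure.

**Lemma 5.** *There are $C_1,\alpha>0$ with the following property. Let $X\subset B$, $0<\rho\le\rho_0$ and $a,b>0$. Consider the set of $s\in X$ that have a drifting event of length at least $b/\rho$, with gap at most $a$ and both margins at least $b$. Its measure is at most*
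$$C_1(a/b)^\alpha\,\nu(X^\rho).$$

*Proof.* We may assume $a\le b/6$. Fix a drifting triple $e$ of length $n\ge b/\rho$, and a value $\xi$ of $d\phi_e$ on $B$ with $\|\xi\|\ge\delta n$. Let $Y$ be the set of $s\in X\cap\operatorname{supp}\nu$ at which $e$ is an event as in the statement. Put
$$r_1=\frac a{\Lambda n},\qquad r_2=\frac b{3\Lambda n}\le\rho,\qquad D=1+\frac{4\Lambda}{\delta\varepsilon_0}.$$

Let $r_1\le r\le r_2/D$ and $R=(D-1)r$. On $Y^r$ we have $|\phi_e|\le2\Lambda nr$. So if $s,s'\in Y^r$ and $|s-s'|<R$, then
$$|\xi(s'-s)|<4\Lambda nr+\varepsilon_0\delta nR=2\varepsilon_0\delta nR .$$
Hence $Y^r\cap B(s,R)$ lies within $2\varepsilon_0R$ of a hyperplane.

Cover $Y^r\cap\operatorname{supp}\nu$ by the $R$-balls centred at a maximal $R$-separated subset. They lie in $Y^{Dr}$ and have multiplicity at most $3^k$. Absolute decay gives $\nu(Y^r)\le\frac12\nu(Y^{Dr})$. Iterating, we get
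$$\nu(Y)\le C(a/b)^\alpha\,\nu(Y^{r_2}),\qquad \alpha=\log2/\log D .$$

On $Y^{r_2}$ the triple $e$ is an event with gap at most $b/2$ and margins greater than $b/2$. By Lemma 1, as $e$ varies, the sets $Y^{r_2}\subset X^\rho$ have multiplicity less than $d^2$. Summing over $e$ proves the lemma. ∎

We need to apply Lemma 5 at scales that depend on $s$. For a connected subgraph $C\subset G_m$ with at least one edge, define:

- $A(C)$, the total width of its vertices, and $W(C)=A(C)/m$;
- $\theta(C)$, the least width of an edge of $C$;
- $\eta(C)$, the greatest width of a hole of $C$, or $0$ if there is none.

Let $L\ge2$ be an integer. Call $C$ an **$L$-island** if
$$\eta\le(1-1/L)\,\theta\qquad\text{and}\qquad \eta/L\le W\le L\theta .$$
An **$L$-chain from $m$** is a sequence of $L$-islands $C_t\subset G_{m_t}$, $0\le t\le r$, with $r\le d$. We require that the $m_t$ be powers of two, that $m\le m_0\le Lm$, and that for $t<r$
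$$W(C_{t+1})\le L\,\eta(C_t),\qquad L^{-1}\le\frac{m_{t+1}\,\eta(C_t)}{A(C_t)}\le L .$$
A **mark** of the chain is a pair $(m_r,w)$ with $w\in2^{\mathbb Z}$ such that $W(C_r)$ or $\eta(C_r)$ lies in $[w,2w)$.

Call $s$ **$(L,K)$-clean at $m$** if, for every mark $(m',w)$ of every $L$-chain from $m$, there is no drifting event of either of these kinds:

- **(a)** length at least $m'/L$, gap at most $w/K$, and both margins at least $w/L$;
- **(b)** length at least $K^2m'$, gap at most $Lw$, and both margins at least $Kw$.

**Lemma 6.** *For $\nu$-almost every $s\in B$ there are numbers $K(L)$ and infinitely many powers of two $m$ such that $s$ is $(L,K(L))$-clean at $m$ for every $L$.*

*Proof.* An island is a union of branches, so there are at most $2^{4d}$ islands at each level. Hence the number of $L$-chains from $m$ is bounded by some $N(L)$, independently of $s$ and $m$.

Fix $L$ and $m$. Let $X_{m',w}$ be the set of $s\in B$ at which $(m',w)$ is a mark of an $L$-chain from $m$. Put $\rho=cw/m'$, where $c=c(L)$ is small.

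In an $L$-chain we have $m_{t+1}\ge m_t/L^2$ and $W(C_{t+1})\le L\eta(C_t)\le L^2W(C_t)$. Hence $m_t\le L^{2d}m'$. Also $w$ is at most $L^{2d+3}$ times each of the numbers
$$W(C_t),\ \theta(C_t)\quad(t\le r),\qquad \eta(C_t)\quad(t<r).$$
Move $s$ by less than $\rho$. The width of any word of length $m_t$ or $m_t+1$, admissible or not, changes by at most $2\Lambda L^{2d}cw$. So for small $c$, the same graphs form a $2L$-chain at the new parameter. That chain has a mark $(m',w')$ with $w'\in\{w/2,w,2w\}$. Therefore
$$\sum_{m',w}\nu\big(X_{m',w}^{\,cw/m'}\big)\le6N(2L)\,\nu(2B).$$
We also take $c\le1$ so small that $\rho\le\rho_0$ for every mark.

Apply Lemma 5 to each $X_{m',w}$. For (a), take $a=w/K$ and $b=cw/L$. For (b), take $a=Lw$ and $b=Kw$, with $K\ge1/c$. The parameters that are not $(L,K)$-clean at $m$ then have measure at most $C(L)K^{-\alpha}$, uniformly in $m$.

Given $\varepsilon>0$, choose $K(L)$ so that these bounds sum over $L$ to less than $\varepsilon$. By Fatou's lemma, the parameters that fail for all large $m$ have measure at most $\varepsilon$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

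## 4. Proof of unique ergodicity

Fix $s$ as in Lemma 6, with $T=T_s$ minimal. Let $\mu$ be an ergodic probability measure whose drift has norm greater than $\delta$. The rest of the argument is deterministic.

### Conventions

List the levels given by Lemma 6 as a sequence $m_*\to\infty$, and fix a nonprincipal ultrafilter on its index set. In this section, levels, words, subgraphs and widths are *sequences*. Assertions about them are meant to hold on a set of indices in the ultrafilter, and limits are taken along it. A *constant* does not depend on the index. All levels tend to infinity.

Write $a\preceq b$ if $a\le Lb$ for some constant $L$. Write $a\prec b$ if $a/b\to0$, and $a\asymp b$ if $a\preceq b\preceq a$. For $b>0$, exactly one of $a\prec b$ and $a\succeq b$ holds. An estimate that holds for every sequence of words in a given family holds uniformly, since one may choose the worst word at each index.

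A positive sequence $w$ defines two **cuts**.

- For the **lower cut** at $w$, *thin* means $\prec w$.
- For the **upper cut** at $w$, *thin* means $\preceq w$.

*Thick* means not thin. A sum of two thin quantities is thin, and any thin quantity is $\prec$ any thick one.

Given an invariant measure $\kappa$ and a cut, a word or interval is thick or thin according to its measure. Since $\kappa$ takes at most $4d$ values on the edges of $G_n$, the thick edges form a well-defined union of branches. An event is **pinched** if its word is thick and its gap is thin.

A pinched event has a thick margin. By Lemma 1 there are therefore fewer than $2d^2$ pinched events. Consequently:

> **(S)** For each $\kappa$, each cut and each level $m$, there is a constant $j$ such that no pinched event has a length $n\asymp m$ with $n\ge2^jm$.

**Lemma 7 (persistence).** *Fix $\kappa$ and a cut. Let $C\subset G_m$ be connected, with at least one edge. Suppose its edges are thick and its holes are thin, and let $h$ be the largest measure of a hole, or $0$ if there is none. Then $C$ has no bridge.*

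*Suppose further that $N\ge m$, that $\kappa(C)/N$ is thick, and that no path in $C$ of length at most $N$ is the word of a pinched event. Then for $m\le n\le N$ the edges of $C^{(n)}$ are thick and its vertices are $h$-regular. In particular, Lemma 4(i) and (2) apply up to level $N$.*

*Proof.* By conservation of measure on one side of a bridge, the measure of the bridge would be at most $F_\kappa(C)\le4dh$, which is thin. So there is no bridge, and $b_1(C)\ge1$.

Let $n$ be the first level in $[m,N]$ at which $C^{(n)}$ has a vertex that is not $h$-regular. Put $n=N$ if there is none. By Lemma 4, $C^{(n)}$ is connected and projects onto the earlier graphs. By (2),
$$\kappa(C^{(n)})\ge\kappa(C)-4dNh\ge\tfrac12\kappa(C).$$
Since $C^{(n)}$ has at most $dN$ vertices, one of them is thick.

Suppose $C^{(n)}$ has a thin edge. By connectedness it has a thin edge $H$ at a thick vertex $u$. The edge $H$ cannot be the only edge on its side of $u$, so Lemma 3 applies. The first alternative would make an edge of $C$ thin. The second would give a pinched event whose word is a path in $C$. Both are excluded.

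So all edges and vertices of $C^{(n)}$ are thick. A vertex that is not $h$-regular would now give a pinched event. Hence $n=N$ and all vertices are $h$-regular. Thickness at the earlier levels follows by projection. ∎

A **core** is a connected subgraph $R\subset G_m$ with $\mu(R)\asymp1$, whose edges have $\mu$-measure $\succeq1/m$ and whose holes have $\mu$-measure $\prec1/m$.

**Lemma 8.** *Let $R\subset G_m$ be a core, and let $u$ be a subword of a path in $R$ with $\ell(u)\succeq m$. Then the frequency in $u$ of each fixed word $v$ tends to $\mu(v)$. In particular, any event with word $u$ is drifting.*

*Proof.* Cutting $u$ into blocks, we may assume that $n=\ell(u)\le m$. The projection $R^{(n)}$ is connected and has total measure $\asymp1$, and its vertices have measure $\succeq1/n$.

Fix a constant $\varepsilon>0$. Call a word of length $n$ bad if the frequency of $v$ in it differs from $\mu(v)$ by more than $\varepsilon$. By the ergodic theorem, the total measure of the bad words tends to zero. So $R^{(n)}$ has a vertex that is not bad.

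The frequency changes by at most $1/n$ along an edge. If the deviation at $u$ exceeded $2\varepsilon$, then $R^{(n)}$ would have at least $\varepsilon n-1$ bad vertices. Their total measure would be $\succeq1$, a contradiction.

Finally, convergence of the letter frequencies shows that $d\phi_e(s)/\ell(u)$ tends to the drift of $\mu$, for any triple $e$ with word $u$. ∎

The measure $\mu$ might be singular. The next lemma shows that suitable cores are nevertheless islands for Lebesgue measure. Call a core $C\subset G_m$ **good** if:

- $m$ is a power of two;
- $\eta(C)\prec W(C)\preceq\theta(C)$;
- every event of length $\asymp m$ whose word is a path in $C$ has gap $\succeq W(C)$.

**Lemma 9.** *Let $n$ be a power of two, and let $M$ be a set of words of length $n$ with total $\mu$-measure $\asymp1$. Then there is a good core $C\subset G_m$, with $m\ge n$ and $m\asymp n$, such that $C^{(n)}$ has a vertex in $M$.*

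*Proof.* Apply (S) to $\mu$ and the lower cut at $1/n$, obtaining a level $m_1=2^jn$. The thin edges of $G_{m_1}$ have total measure tending to zero, and the thick edges form at most $4d$ components. So the cores at level $m_1$ have total measure tending to one. Some core $R$ therefore has a vertex whose prefix lies in $M$.

Lemma 7 applies to $R$ with $N=Lm_1$, for every constant $L$. Put $W_0=A(R)/m_1$. Formula (2) for Lebesgue measure gives $F_{\rm Leb}(R)\le W_0/(L-1)$ for every $L$. Hence $F_{\rm Leb}(R)\prec W_0$.

Now apply (S) to Lebesgue measure and the lower cut at $W_0$, obtaining $m=2^{j'}m_1$. Put $C=R^{(m)}$. By Lemma 7, Lemma 4 and (2), $C$ is a core that projects onto $R$, with $W(C)\asymp W_0$ and $\eta(C)\prec W_0$.

The edges of $C$ have total width $\asymp mW_0$, and those of width $\prec W_0$ contribute $\prec mW_0$. So the edges of $C$ of width $\succeq W_0$ have a component $D$ with $A(D)\asymp mW_0$. All holes of $D$ have width $\prec W_0$.

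Thus Lemma 7 applies to $D$, for Lebesgue measure and $N=Lm$, with $L$ any constant. Formula (2) for $\mu$ then gives $F_\mu(D)\prec1/m$. So no hole of $D$ is an edge of the core $C$. Since $C$ is connected, $D=C$, and hence $\theta(C)\succeq W_0$.

The same application of Lemma 7 shows that paths in $C$ of length $\asymp m$ have width $\succeq W_0$. By the choice of $m$, their events have gap $\succeq W_0$. ∎

A **chain** will now mean a sequence of good cores that is an $L$-chain from $m_*$ for some constant $L$.

**Lemma 10.** *Let $C\subset G_m$ be the last term of a chain. For Lebesgue measure, the following hold.*

*(a) For the lower cut at $W(C)$, no pinched event of length $\asymp m$ has as its word a subword of a vertex of $C$.*

*(b) If $\eta(C)>0$, then for the upper cut at $\eta(C)$, no pinched event of length $\succ m$ has as its word a path in $C$.*

*Proof.* Suppose there is such an event. One of its margins, say the left, is thick. If the right margin is thin, Lemma 2 gives a shorter event of comparable length, with thin gap and thick left margin. By Lemma 1 this can be repeated fewer than $d^2$ times.

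We reach an event on a subword of comparable length, with thin gap and two thick margins. It is drifting by Lemma 8. For a sufficiently large constant $L$, it violates condition (a) or (b), respectively, in the definition of $(L,K(L))$-clean. ∎

**Proposition 11.** *If the last term $C$ of a chain has a hole, then the chain can be extended by a good core $C'$ with $b_1(C')>b_1(C)$, provided it has at most $d$ terms.*

*Proof.* Let $C\subset G_m$, and write $A,W,\eta$ for its quantities. Then $C$ is an $\eta$-component for Lebesgue measure.

*Step 1: $C$ survives up to a level $\asymp A/\eta$.* Let $N\ge m$ be the first level at which $C^{(N)}$ has a vertex that is not $\eta$-regular. By (2), $N$ is finite and $(N-m)\eta\le A$.

For the upper cut at $\eta$, no path in $C$ is the word of a pinched event. For lengths $\asymp m$ this holds because $C$ is good. For lengths $\succ m$ it is Lemma 10(b).

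If $N\prec A/\eta$, then $A/N$ is thick, and Lemma 7 contradicts the definition of $N$. Since $A/\eta\succ A/W=m$, we conclude that $N\asymp A/\eta\succ m$.

Choose a power of two $n\in(N/4,N/2]$ and put $M=C^{(n)}$. By Lemma 4, $M$ is an $\eta$-component, $b_1(M)=b_1(C)$, and $M$ has a hole of width $\eta$. Formula (2) for $\mu$, at the levels $N$ and $n$, gives $\mu(M)\ge\mu(C)/2$.

*Step 2: the next term.* By Lemma 9 there is a good core $C'\subset G_{m'}$, with $m'\ge n$ and $m'\asymp n$, such that $M'=(C')^{(n)}$ shares a vertex with $M$. Write $W',\eta'$ for its quantities.

We claim that $W'\preceq\eta$. Otherwise every edge of the connected graph $M'$ has width $\succeq W'\succ\eta$, so $M'\subset M$. But then
$$A(C')\le A(M')\le A(M)\le A,$$
and hence $W'\preceq A/n\asymp\eta$. This contradiction proves the claim. Since also $m'\asymp A/\eta$, the core $C'$ extends the chain.

*Step 3: the Betti number increases.* For $n\le n'<m'$, the vertices of $(C')^{(n')}$ have width $\succeq W'$. Since $\eta'\prec W'$, they are $\eta'$-regular by Lemma 10(a). Applying Lemma 4(ii) repeatedly, we find that $M'$ is an $\eta'$-component with $b_1(M')=b_1(C')$. It has no bridge, by Lemma 7.

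Now $\eta'\prec W'\preceq\eta$. So $M'$ contains $M$, and it also contains a hole of $M$ of width $\eta$. That edge is not a bridge of $M'$. Hence $b_1(C')=b_1(M')>b_1(M)=b_1(C)$. ∎

**Conclusion.** Lemma 9, with $n=m_*$ and $M$ the set of all words of that length, gives a chain with one term. The Betti numbers of cores lie between $1$ and $d$. So Proposition 11 leads, in fewer than $d$ steps, to a good core with no hole. Since $G_m$ is connected, this core is all of $G_m$.

By Lemma 8, the frequency of each fixed word $v$ tends to $\mu(v)$ uniformly over all admissible words of length $m$. Hence every invariant probability measure gives $I_v$ the mass $\mu(v)$, and $T$ is uniquely ergodic. Also $\epsilon_m\ge\theta(G_m)\succeq1/m$, so $\limsup n\epsilon_n>0$.

## 5. Proof of the bound (1)

We return to ordinary numbers. The uniform convergence just proved shows that all sufficiently long events of $T$ are drifting.

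Apply Lemma 5 with $X=B$, $\rho=\rho_0$, $a=2^{-j}$ and $b=2^{-j}j^{2/\alpha}$, for all large $j$. Put $E(x)=(\log(1/x))^{1+2/\alpha}$. By the Borel–Cantelli lemma, we may assume that $s$ has the following property:

> For all small $x>0$, each drifting event with gap at most $x$ has a margin at most $x(E(x)-1)$.

We claim that a sufficiently long event with word $u$ and gap $x>0$ satisfies
$$|u|\le3x\,E(x)^{d^2+1}.\tag{3}$$
Here $x$ is small, because widths tend to zero. If (3) fails, then one margin, say the left, exceeds $xE(x)^{d^2+1}$. Apply the property above and Lemma 2 repeatedly, noting that $E$ is decreasing. We obtain distinct long events with gaps at most $xE(x)^t$, for $t=0,\dots,d^2$. Their left margins all exceed $xE(x)^{d^2+1}$. This contradicts Lemma 1.

Combine (3) with Lemma 3, for a fixed large $m$. We get a constant $A_1$ such that, for all large $n$,
$$|u|\le|H|\,\big(\log(1/\epsilon_n)\big)^{A_1}$$
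for every edge $H$ of $G_{n-1}$ and each endpoint $u$ of $H$.

The graph $G_{n-1}$ is connected and its edges have at most $4d$ different widths. The smallest is $\epsilon_n$, and the largest is at least $x_d/(dn)$. Hence
$$\frac{x_d}{dn}\le\epsilon_n\big(\log(1/\epsilon_n)\big)^{4dA_1}.$$
This gives $\log(1/\epsilon_n)\le2\log n$ for large $n$, and then (1). Theorem A is proved. ∎

## 6. Proofs of Theorem B(a) and Corollary C

By Keane's theorem [K], $T_\lambda$ is minimal whenever the coordinates of $\lambda$ are rationally independent.

*Theorem B(a).* By analyticity, for almost every $s$ the coordinates of $\beta(s)$ are rationally independent and $Q(\beta,d\beta)\ne0$. So $T_s$ is minimal and Lebesgue measure has nonzero drift. Apply Theorem A. ∎

*Corollary C.* For part 1, let $\beta$ be a local $C^2$ parametrization, and suppose that $\beta^{-1}\mathcal N$ has positive measure. By Theorem A, the $C^1$ functions $\omega_i=Q(\beta,\partial_i\beta)$ vanish almost everywhere on this set. At its density points their derivatives vanish too. Since
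$$\partial_j\omega_i-\partial_i\omega_j=2Q(\partial_j\beta,\partial_i\beta),$$
the tangent space at such a point is isotropic. Its dimension is then at most $d-g$, contrary to hypothesis.

In part 2, Lebesgue measure has nonzero drift outside a proper subspace, respectively at every point of the line.

In part 3, hyperplanes are null, so almost every $T_\lambda$ is minimal. Lebesgue measure has nonzero drift because $Q(\lambda,e_1)=\tau_1>0$. ∎

## 7. Proof of Theorem B(b)

By part (a) we may assume that $\beta$ is Legendrian. Let $V=\mathbb R^d/\ker Q$, and let $\Gamma\subset V$ be the image of $\mathbb Z^d$, which is a lattice.

Differentiating $Q(\beta,d\beta)=0$ as in §6 shows that $\beta(s)$ and its first partial derivatives span an isotropic subspace $\mathcal L(s)\subset V$. The image of $\beta$ spans $V$, so $\dim\mathcal L(s)\ge2$ off a closed null set. This is impossible for $g=1$. So $g=2$, and $\mathcal L(s)$ is Lagrangian off that null set.

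By the constant rank theorem, there we may write locally
$$\beta(s)=c(s)\,f(t(s))\quad\text{in }V .$$
Here $c$ is a scalar function, $t$ is an analytic submersion to $\mathbb R$, and $f$ is an analytic curve with $\mathcal L=\operatorname{span}(f,f')$. No nonzero linear form vanishes on an arc of $f$. Put $f_\vartheta=\cos\vartheta\,f+\sin\vartheta\,f'$.

### A Diophantine consequence of non-unique ergodicity

Let $T_s$ be minimal, with distinct ergodic probability measures $\mu_1,\mu_2$. We have
$$Q(\beta(s),\hat\mu_i)=\int(T_sz-z)\,d\mu_i=0 .$$
Outside a null set of parameters, Theorem A shows that both drifts vanish. Hence $\hat\mu_i\in\mathcal L(s)^\perp=\mathcal L(s)$.

For $z\in I_a$ we have
$$\mu_i[0,T_sz)-\mu_i[0,z)=Q(\hat\mu_i,e_a).\tag{4}$$
A linear relation between $\hat\mu_1$ and $\hat\mu_2$ in $V$ would therefore give a continuous invariant function $c_1\mu_1[0,z)+c_2\mu_2[0,z)$. By minimality this function is zero, so $c_1=c_2=0$. Thus $\hat\mu_1,\hat\mu_2$ is a basis of $\mathcal L(s)$.

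Divide the domain into $m$ intervals of $\mu_2$-measure $1/m$, and let $J_m$ be one of least $\mu_1$-measure. Then $m\mu_1(J_m)\to0$. Otherwise $\mu_1\ge c\mu_2$ for some $c>0$, whereas the two measures are mutually singular.

Some point of $J_m$ returns to $J_m$ within $m$ steps. Let $\gamma_m\in\Gamma$ be the image of the vector that counts the letters of this orbit segment. It is nonzero, since there are no periodic points. By (4), $|Q(\hat\mu_i,\gamma_m)|\le\mu_i(J_m)$.

Choose $\vartheta$ with $f_\vartheta(t)$ parallel to $\hat\mu_1$, where $t=t(s)$. Then for some integer $C$,
$$\|\gamma_m\|\le Cm,\qquad |Q(f_{\vartheta+\pi/2}(t),\gamma_m)|\le C/m,\qquad Q(f_\vartheta(t),\gamma_m)=o(1/m).\tag{5}$$
It remains to show that the $t$ admitting such $\vartheta$, $C$ and nonzero $\gamma_m$ form a null set.

### Excluding (5)

We use the following case of the nondivergence theorem of Kleinbock and Margulis [KM, Proposition 3.4 and Theorem 5.2].

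> Let $\mathcal F$ be a finite-dimensional space of analytic functions near $t_0\in\mathbb R$. There are a neighbourhood $J_0$ of $t_0$ and $C_2,\alpha_2>0$ with the following property. Let $J\subset J_0$ be an interval and $0<\rho\le1/4$. Let $h(t)$ be invertible $4\times4$ matrices, defined near $t_0$, all of whose minors lie in $\mathcal F$. Suppose that $\sup_{t\in J}\operatorname{covol}(h(t)\Delta)\ge\rho$ for every nonzero primitive subgroup $\Delta\subset\mathbb Z^4$. Then for $\zeta\le\rho$, the $t\in J$ for which $h(t)\mathbb Z^4$ has a nonzero vector of norm less than $\zeta$ have measure at most $C_2(\zeta/\rho)^{\alpha_2}|J|$.

Near a given $t_0$, choose constant vectors $v_3,v_4$ that complete $f,f'$ to a basis of $V$. Identify $\Gamma$ with $\mathbb Z^4$. For $0<\varepsilon<1$ and an angle $\psi$, define
$$h_m(t)\gamma=\Big(\varepsilon^{-3}m\,Q(f_\psi(t),\gamma),\ \ \varepsilon m\,Q(f_{\psi+\pi/2}(t),\gamma),\ \ \tfrac\varepsilon m\,Q(v_3,\gamma),\ \ \tfrac\varepsilon m\,Q(v_4,\gamma)\Big).$$
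The minors lie in a fixed space $\mathcal F$. The determinant does not depend on $m$, $\varepsilon$ or $\psi$, and near $t_0$ its absolute value is at least some $\rho\in(0,1/4]$.

We claim that for fixed $J,\varepsilon,\psi$, the quantity $\sup_J\operatorname{covol}(h_m\Delta)$ tends to infinity with $m$, uniformly over $\Delta$ of rank $1$, $2$ or $3$.

Let $P\subset V$ be a real subspace, and restrict the forms $Q(f(t),\cdot)$ and $Q(f'(t),\cdot)$ to $P$. If $\dim P=1$, the first form is nonzero for some $t\in J$. If $\dim P\ge2$, the two forms are independent for some $t\in J$. Otherwise a Wronskian of two analytic functions would vanish on $J$, and a nonzero linear form would vanish on an arc of $f$.

So for $\dim P\le3$, some maximal minor of $h_m(t)|_P$ that carries a positive power of $m$ does not vanish identically on $J$. The Grassmannians are compact, and the covolumes of subgroups of $\Gamma$ are bounded below. This proves the claim.

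Now fix $C$. Suppose that $t$ satisfies (5), and let $\psi$ be a rational number within $\varepsilon^4$ of $\vartheta$. Then
$$\|h_m(t)\gamma_m\|<C'\varepsilon\qquad\text{for all large }m,$$
where $C'$ is independent of $\varepsilon$ and $t$. Choose $\varepsilon$ with $C'\varepsilon\le\rho$ and $C_2(C'\varepsilon/\rho)^{\alpha_2}\le\frac12$.

For each rational $\psi$ and each $m_0$, consider the set of $t$ for which $h_m(t)\Gamma$ has a nonzero vector of norm less than $C'\varepsilon$ for all $m\ge m_0$. By the claim and the nondivergence theorem, this set occupies at most half of every interval $J\subset J_0$. So it is null, by the Lebesgue density theorem.

Countably many of these sets cover the solutions of (5). Since $s\mapsto t(s)$ is a submersion and almost every $T_s$ is minimal, Theorem B(b) follows. ∎
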